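# Thin extensions, excluded minors, and approximation schemes for weighted connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set of edges is a *thin extension* of a connected graph if the enlarged graph can be taken apart along cuts of bounded size. An optimal thin extension can be found in polynomial time, however large the tree-width of the graph that supplies the new edges. We prove two decomposition theorems, one for planar graphs and one for graphs with an excluded minor. They say that the difference between two solutions of a connectivity problem splits, with little loss, into thin changes.

As applications we obtain polynomial time approximation schemes, for arbitrary edge costs and without duplication of edges, for Minimum $k$-Edge-Connected and Minimum $k$-Vertex-Connected Spanning Subgraph on planar graphs, for every fixed $k$, and for Weighted Tree Augmentation on every class of graphs with an excluded minor.

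## 1 Introduction

Baker's technique [1] gives up a small fraction of a planar graph in order to cut the rest into pieces of bounded tree-width. Grohe [12] carried the technique over to all classes with an excluded minor. He treated problems with local constraints, such as vertex cover and dominating set, and asked whether the traveling salesman problem also has a polynomial time approximation scheme (PTAS) on these classes.

In network design, a small fraction of the input may cost far more than an optimal solution. The usual remedy has two steps. One first passes to a *spanner*, a subgraph whose cost is comparable to the optimum and that still contains a good solution. One then buys and contracts a cheap part of it. This is how Klein [14] treats the planar traveling salesman problem, and how Demaine, Hajiaghayi, and Kawarabayashi [9] answered Grohe's question.

Both steps run into trouble if the network must survive failures and each edge can be bought only once. A short detour cannot replace an edge if the solution already uses the detour. A cheap connected subgraph cannot be contracted, because making it highly connected may be expensive.

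We take another route. Instead of the input graph, we decompose the union of the current solution $A$ and an optimal solution $O$, whose cost is automatically small. The algorithm does not know $O$, and the parts of the decomposition are too large to enumerate. But the connected graph $A$ has only polynomially many small cuts, and these can serve as the states of a dynamic program. This leads to the following results, stated precisely in Section 5.

**Theorem A.** *For every fixed $k$, the problems of finding a minimum-cost $k$-edge-connected and a minimum-cost $k$-vertex-connected spanning subgraph of a planar graph have a PTAS.*

**Theorem B.** *Weighted Tree Augmentation has a PTAS on every class of graphs with an excluded minor.*

Both algorithms are deterministic and allow arbitrary non-negative costs. Theorem A also covers capacities and vertex-dependent requirements. A simple planar graph has a vertex of degree at most 5, so fixing $k$ is no restriction for simple graphs. Theorem B holds for a more general covering problem, and its proof does not use the Robertson–Seymour structure theorem. We have not proved the common generalization, a PTAS for every $k$ on every class with an excluded minor.

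For unit costs, schemes on planar graphs are due to Czumaj, Grigni, Sissokho, and Zhao [8] for $k=2$, to Zheng [22] for $k=3$, and to Neuwohner, Traub, and Zenklusen [18] for all $k$. For arbitrary costs, Berger, Czumaj, Grigni, and Zhao [2] gave quasi-polynomial schemes for 2-edge- and 2-vertex-connectivity. Berger and Grigni [3] then gave a PTAS for 2-edge-connectivity, which includes planar tree augmentation. The schemes in [4, 5] allow several copies of an edge to be bought. To our knowledge, Theorem A is new for edge-connectivity $k\ge3$ and for vertex-connectivity $k\ge2$, and no PTAS as in Theorem B was known beyond planar graphs.

Several ideas are borrowed. Analyzing local search by separating the union of two solutions goes back to Mustafa and Ray [17] and Chan and Har-Peled [6], who use moves of bounded size. Protecting connectivity by $k$ consecutive layers is close to the decomposition in [18]. Thin sets of links, the dynamic program that finds them, and the assignment of tree edges to the links responsible for them come from the work of Traub and Zenklusen [20, 21] on tree augmentation in general graphs.

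Section 2 collects the tools. Thin extensions are the subject of Section 3. Section 4 contains the decomposition theorems, and Section 5 the algorithms. Section 6 gives some consequences.

## 2 Preliminaries

Graphs are finite, undirected, and loopless, and may have parallel edges. We identify a set $F$ of edges of $G=(V,E)$ with the spanning subgraph $(V,F)$. Costs $c(e)$ are non-negative integers, and $c(F)=\sum_{e\in F}c(e)$. The size of the input is denoted by $N$.

The *elements* of a graph are its vertices and edges. An *$(s,t)$-separator* is a set of elements, other than $s$ and $t$, that meets every $s$–$t$ path.

**Graph minors.** A graph is *$K_h$-free* if it has no $K_h$ minor. The only fact about such graphs that we need is the following, and we use it only in the analysis.

**Theorem 2.1 (Klein, Plotkin, and Rao [13]; see also [11]).** *For every $h$ there is a constant $a_h$ with the following property. For every $K_h$-free graph $J$, integer $r\ge1$, and $0<\eta<1$, there is a random partition of the vertices of $J$ such that*

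1. *any two vertices in the same part have distance at most $a_hr/\eta$ in $J$;*
2. *for every vertex $v$, the ball of radius $r$ around $v$ lies in a single part with probability at least $1-\eta$.*

**Plane graphs.** Let $X$ be a connected plane graph. The nodes of the *incidence graph* $\Gamma(X)$ are the faces and the elements of $X$. A face is adjacent to the elements on its boundary. The graph $\Gamma(X)$ is planar and bipartite. Subgraphs always inherit their embedding.

**Lemma 2.2.** *Let $X$ be a connected plane graph.*

1. *Let $K$ be a connected spanning subgraph of $X$. Map each element of $K$ to itself, and each face of $X$ to the face of $K$ containing it. This map does not increase distances from $\Gamma(X)$ to $\Gamma(K)$.*
2. *Let $M$ be an inclusion-minimal $(s,t)$-separator of $X$. Any two members of $M$ are linked by a sequence of distinct members of $M$ in which consecutive ones lie on a common face.*

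*Proof.* (1) If a path in $\Gamma(X)$ passes through a deleted edge, its two neighbors on the path are mapped to the same face.

(2) Subdivide every edge, so that $M$ becomes a set of vertices. Let $C$ and $C'$ be the components of $s$ and $t$ after deleting $M$. By minimality, every member of $M$ has neighbors in both. Hence the complement of $C$ is connected, and the edges leaving $C$ form a cycle of the dual graph. The ends of these edges outside $C$ are exactly the members of $M$, and consecutive edges of the dual cycle lie on a common face. ∎

**Logic.** We use monadic second-order logic (MSO) with quantification over sets of vertices and sets of edges. Vertices and edges may carry labels from a fixed finite set. The *$q$-type* of a structure is the set of MSO sentences of quantifier rank at most $q$ that it satisfies.

We need the standard composition theorem [7, 16]. For a fixed finite vocabulary there are finitely many $q$-types. Suppose a structure is obtained from a bounded number of others by taking their disjoint union, identifying elements named by constants, and renaming or forgetting constants. Then its $q$-type can be computed from their $q$-types and the pattern of these operations.

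## 3 Thin extensions

**Definition 3.1.** A connected graph $K$ has *congestion* at most $w$ if it has a spanning tree $R$ such that, for every edge $e$ of $R$, at most $w$ edges of $K$ join the two components of $R-e$ (cf. [19]).

Let $B$ be a connected spanning subgraph of $G$. A set $F$ of edges of $G$ is a *$w$-thin extension* of $B$ if $B\cup F$ has congestion at most $w$. We allow $F$ to contain edges of $B$.

The next lemma is well known.

**Lemma 3.2.** *If every face of a connected plane graph $K$ has distance at most $\rho$ from a fixed face in the dual graph, then $K$ has congestion at most $2\rho+1$.*

*Proof.* Take a breadth-first search tree of the dual, rooted at the fixed face. The edges of $K$ whose duals are not in this tree form a spanning tree $R$. The cut determined by an edge of $R$ is dual to the fundamental cycle of that edge, which has length at most $2\rho+1$. ∎

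**Theorem 3.3.** *Fix $w$ and an MSO formula $\varphi(F)$. Given a labeled graph $G$ of maximum degree 3, edge costs, and a connected spanning subgraph $B$, one can do the following in time $N^{O(w)}$. If some $w$-thin extension $F$ of $B$ satisfies $B\cup F\models\varphi(F)$, find a set $F^*$ with $B\cup F^*\models\varphi(F^*)$ that costs no more than any such $F$. Every set that the algorithm returns satisfies $\varphi$ in this sense.*

*Proof.* Let $q$ be the quantifier rank of $\varphi$, and fix a linear order of the edges.

For $S\subseteq V$ and $F\subseteq E$, the *fragment* of $F$ at $S$ consists of the vertices in $S$ and the edges of $B\cup F$ with an end in $S$, together with their labels and the predicate $F$. Its *weight* is half the sum, over $v\in S$, of the costs of the $F$-edges at $v$.

We consider only fragments in which at most $w$ edges leave $S$, and we name these edges by constants, in order. The *state* of a fragment consists of $S$, the set of leaving edges, and the $q$-type of the fragment.

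Since $B$ is connected, $S$ is determined up to complementation by the edges of $B$ leaving it. So there are $N^{O(w)}$ states, and we can list them.

We store at most one fragment per state, in order of increasing $|S|$. Consider every partition $S=\{v\}\cup S_1\cup S_2\cup S_3$ in which each nonempty $S_i$ has a stored fragment. Consider every choice of stored fragments for the $S_i$ and of $F$-edges at $v$. If these choices agree about which edges between the four parts belong to $F$, and at most $w$ edges leave $S$, their union is a fragment at $S$. Its weight is the sum of the four weights, and its state is determined by theirs, by the composition theorem. For each state we keep the lightest union found. Finally we return the lightest stored fragment at $V$ whose type implies $\varphi$, if there is one.

Let $F$ be a $w$-thin extension, and root a spanning tree $R$ witnessing this. Every vertex has at most three children in $R$. By induction from the leaves, if $S$ is the set of descendants of a vertex, then the state of $F$ at $S$ has a stored fragment of no greater weight than the fragment of $F$. The case $S=V$ gives the theorem. ∎

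The theorem assumes nothing about the tree-width of $G$.

## 4 Decomposition theorems

**Survivable subgraphs of planar graphs.** Fix $k\ge1$. An instance of Survivable Spanning Subgraph of order $k$ consists of

- a graph $G=(V,E)$ with edge costs,
- a *capacity* $u(x)\in\{1,\dots,k\}$ for every element $x$, and
- a *requirement* $r(v)\in\{1,\dots,k\}$ for every vertex $v$.

A set $F\subseteq E$ is *feasible* if, for all distinct $s,t\in V$, every $(s,t)$-separator of $F$ has total capacity at least $\min\{r(s),r(t)\}$. A separator of smaller capacity is *deficient*. It has fewer than $k$ members. Feasible sets are connected, and we seek one of minimum cost.

Let $r\equiv k$. If edges have capacity 1 and vertices capacity $k$, the feasible sets are the $k$-edge-connected spanning subgraphs. If $G$ is simple and $u\equiv1$, they are the $k$-vertex-connected spanning subgraphs, by Menger's theorem.

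**Definition 4.1.** Let $G$ be a plane graph and $A\subseteq E$ connected. A set $F\subseteq E$ is *$D$-close* to $A$ if some face of $A\cup F$ has distance at most $D$ in $\Gamma(A\cup F)$ from every edge of the symmetric difference of $A$ and $F$.

**Theorem 4.2.** *Let $G$ be a plane graph, let $A$ and $O$ be feasible, and let $0<\eta<1$. Put $D=\lceil 2a_5k/\eta\rceil+1$. There are feasible sets $F_1,\dots,F_p$, with $p\le|E|$, that are $D$-close to $A$ and satisfy*
$$\sum_{i=1}^p\bigl(c(A)-c(F_i)\bigr)\ge(1-\eta)\,c(A)-c(O).$$

*Proof.* Let $X=A\cup O$, and apply Theorem 2.1 to $\Gamma(X)$ with radius $2k$. The *core* $P^\circ$ of a part $P$ is the set of nodes whose ball of radius $2k$ lies in $P$. Choose a partition for which the edges of $A$ in cores have total cost at least $(1-\eta)c(A)$. For each part $P$ that contains an edge, let
$$F_P=(A\setminus P^\circ)\cup(O\cap P).$$
We have $c(A)-c(F_P)\ge c(A\cap P^\circ)-c(O\cap P)$, and summing over the parts gives the required inequality. By Lemma 2.2(1), a face incident with an edge in $P$ shows that $F_P$ is $D$-close to $A$.

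Suppose that $F=F_P$ has a deficient $(s,t)$-separator $Y$. Then $Y\cup(X\setminus F)$ is an $(s,t)$-separator of $X$. Let $M$ be a minimal separator contained in it. Every vertex of $M$, and every edge of $M$ that lies in $F$, belongs to $Y$.

If $M$ contained no edge of $A\setminus F$, then $M\cap(V\cup A)\subseteq Y$ would be a deficient separator of $A$. So $M$ contains an edge of $A\setminus F$, and this edge lies in $P^\circ$. In the same way, $M$ contains an edge of $O\setminus F$, and this edge lies outside $P$.

Link the first edge to the second by a sequence as in Lemma 2.2(2). Consecutive members have distance 2 in $\Gamma(X)$. Hence the last member in $P^\circ$ is followed by at least $k$ members in $P\setminus P^\circ$. All edges of $X$ in $P\setminus P^\circ$ belong to $F$. So these $k$ members belong to $Y$, a contradiction. ∎

**Laminar families in graphs with excluded minors.** An instance of Laminar Cut Cover consists of

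- a graph $G=(V,E)$,
- a laminar family $\mathcal L$ of nonempty proper subsets of $V$, each inducing a connected subgraph of $G$, and
- a set of edges of $G$, called *links*, with costs.

A *solution* is a set of links such that each member of $\mathcal L$ contains exactly one end of at least one of them. We seek a solution of minimum cost.

Let $T$ be the rooted inclusion tree of $\mathcal L\cup\{V\}$. We identify $U\in\mathcal L$ with the tree edge from $U$ to its parent. The *path* of a link is the path in $T$ between the smallest sets containing its two ends. A solution is thus a set of links whose paths cover all edges of $T$. Links whose path has no edge are discarded.

A path in $T$ is *vertical* if it joins a node to one of its ancestors. The path of a link splits at its highest node into at most two vertical paths, the *halves* of the link. Each half is given the full cost of the link. A *bottom segment* of a half is a subpath starting at its lower end.

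**Lemma 4.3.** *Let $Z$ be a set of tree edges, and for each $e\in Z$ let $Q_e$ be a vertical path with top edge $e$. In polynomial time one can select edge-disjoint paths $Q_e$ that cover $Z$.*

*Proof.* Repeatedly select $Q_e$ for an uncovered $e\in Z$ of least depth. Suppose a later path shared an edge with an earlier one. Then its top edge, which is no higher than that of the earlier path, would lie on the earlier path and would already have been covered. ∎

Let $A$ be a solution. Apply Lemma 4.3 to all tree edges, taking for $Q_e$ a bottom segment of a half of a link in $A$. This partitions the edges of $T$ into vertical paths, which we call *duties*. Two bottom segments of the same half intersect, so each link of $A$ has at most two duties.

Put $y(e)=c(f)$ if $e$ is the top edge of a duty of $f$, and $y(e)=0$ otherwise. The total $y$-weight is at most $2c(A)$.

Fix $0<\delta<1$. A tree edge $e$ is *free* if some link $\ell$, not necessarily in $A$, has a half with a bottom segment $Q$ such that $e$ is the top edge of $Q$ and $y(Q)\ge c(\ell)/\delta$.

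**Lemma 4.4.** *In polynomial time one can find links of total cost at most $2\delta c(A)$ that cover all free edges.*

*Proof.* Apply Lemma 4.3 to the free edges and the segments that make them free. The selected segments are edge-disjoint, and the link of a segment $Q$ costs at most $\delta y(Q)$. ∎

**Definition 4.5.** A *piece* is a subpath, with at least one edge, of the path of a link. Its cost is the least cost of a link whose path contains it.

A *move* is a pair $(A',P)$ of a set $A'\subseteq A$ and a set $P$ of pieces such that every non-free edge in a duty of a link of $A'$ lies on a piece in $P$. The move is *$w$-thin* if every node of $T$ lies on at most $w$ of the pieces in $P$ and the paths of the links in $A'$, counted together.

The purpose of free edges is the following. An optimal solution may send many links across the same tree edge, and then it does not split into thin moves directly. Such edges can be covered cheaply, but one covering link may be needed by many different moves. Free edges let us dispose of these shared links in advance, without knowing the optimal solution.

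**Theorem 4.6.** *For all $h$ and $0<\gamma,\delta<1$ there is a $w$ with the following property. Let $G$ be $K_h$-free, let $A$ be a solution with duties and free edges as above, and let $O$ be an optimal solution. Then there are $w$-thin moves $(A_i,P_i)$, with the $A_i$ pairwise disjoint, such that*
$$\sum_ic(A_i)\ge(1-2\gamma)\,c(A),\qquad \sum_ic(P_i)\le c(O)+2\gamma c(A).$$

*Proof.* Let $X$ be the disjoint union of $A$ and $O$, so that $c(X)\le2c(A)$. Let $K=\lceil4/(\gamma\delta)\rceil$. A tree edge is *crowded* if it lies on the paths of more than $K$ links of $X$, and *sparse* otherwise.

*In a first step, we deal with the crowded edges.* Giving the value $1/K$ to every half of every link in $X$ covers the crowded edges fractionally. The incidence matrix of tree edges and vertical paths is a network matrix, and hence totally unimodular. So the crowded edges are covered by a set $S$ of halves with
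$$c(S)\le 2c(X)/K\le\gamma\delta\,c(A).$$
By Lemma 4.3 they are covered by edge-disjoint bottom segments $Q_s$ of these halves, at most one for each $s\in S$.

Let $Q'_s$ be the longest bottom segment of $Q_s$ whose $y$-weight is less than $c(s)/\delta$. It may be empty. All other edges of $Q_s$ are free.

Call a link of $A$ *bad* if the top edge of one of its duties lies in some $Q'_s$, and *good* otherwise. The bad links cost at most
$$\sum_sy(Q'_s)\le c(S)/\delta\le\gamma c(A).$$

Suppose that $Q'_s$ shares an edge with a duty of a good link $f$. Both paths are vertical, and the top edge of the duty is not in $Q'_s$. So the top edge of $Q'_s$ lies in the duty. Since duties are disjoint, each $Q'_s$ meets at most one duty of a good link. We call the intersection a *private piece* of $f$.

The private pieces are edge-disjoint and cost at most $c(S)\le\gamma c(A)$ in total. The private pieces of a good link cover all crowded non-free edges in its duties.

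*In a second step, we divide the sparse edges into classes.* Contract all crowded edges of $T$, obtaining a tree $\bar T$. Each link of $X$ has a path in $\bar T$, formed by its sparse edges.

For a node $\nu$ of $\bar T$, define a graph $J_\nu$ whose vertices are the edges from $\nu$ to its children. Two of them are adjacent if the path of some link of $X$ uses both. These vertices are pairwise disjoint members of $\mathcal L$, and a link using two of them joins the two sets. As the sets are connected in $G$, the graph $J_\nu$ is a minor of $G$. Its maximum degree is at most $K$.

Apply Theorem 2.1 to every $J_\nu$ with radius 1 and $\eta=\gamma/2$, and call the parts *groups*. Because the degree is bounded, every group has at most $b$ members, for some $b$ depending only on $h$, $\gamma$, and $K$.

A link of $X$ is *broken* if its path uses two child edges of a node $\nu$ that lie in different groups. This can happen only at the highest node of its path in $\bar T$. So each link is broken with probability at most $\gamma/2$. Fix partitions for which the broken links cost at most $\gamma c(X)/2\le\gamma c(A)$.

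Join two sparse edges if they are consecutive on the path in $\bar T$ of a link of $X$, unless they are child edges of the same node in different groups. The connected components of this relation are the *classes*.

We claim that a class has at most $1+Kb$ edges incident with any node $\nu$ of $\bar T$. Since $\bar T$ is a tree, a shortest chain of joins between two edges at $\nu$ uses only edges at $\nu$. Child edges of $\nu$ are joined only within a group. The parent edge of $\nu$ is sparse, so it is joined to at most $K$ child edges. Hence the edges of a class at $\nu$ either lie in one group, or consist of the parent edge and edges from at most $K$ groups. This proves the claim.

*In the third step, we form the moves.* A *strand* is the path of an unbroken link of $X$ that has a sparse edge, or a half of a broken link of $O$. Every strand has a sparse edge, and all its sparse edges lie in one class. We say that it *belongs* to this class.

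For a class $C$, let $A_C$ consist of the good unbroken links of $A$ whose paths belong to $C$. Let $P_C$ consist of the strands from $O$ that belong to $C$ and the private pieces of the links in $A_C$.

To see that $(A_C,P_C)$ is a move, let $e$ be a non-free edge in a duty of a link in $A_C$. If $e$ is crowded, a private piece covers it. If $e$ is sparse, then $e\in C$. Some link of $O$ covers $e$, and the strand of this link through $e$ is in $P_C$.

For each good link of $A$ that has no sparse edge, we form one further move, consisting of this link and its private pieces.

The moves contain each good unbroken link of $A$ exactly once. They pay once for each private piece, at most once for each unbroken link of $O$, and at most twice for each broken one. This gives the two inequalities.

Finally, consider a node $x$ of $T$, contracted into the node $\nu$ of $\bar T$. A strand through $x$ that belongs to $C$ uses an edge of $C$ incident with $\nu$. So there are at most $K(1+Kb)$ such strands. The private pieces of a link are edge-disjoint subpaths of its path, so at most two of them contain $x$. All moves are therefore $w$-thin for $w=3K(1+Kb)$. ∎

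## 5 Approximation algorithms

A PTAS computes, for every fixed $0<\varepsilon\le1$ and in polynomial time, a solution of cost at most $1+\varepsilon$ times the optimum. The problems considered here are monotone, so an instance has a solution exactly if the set of all edges, or of all links, is one. We assume that this is the case.

**Survivable spanning subgraphs.** Theorem 3.3 does not apply directly to the changes in Theorem 4.2, because the unchanged part of $A$ may have large tree-width. The next proof shows that the part far from the change can be replaced by a forest.

**Lemma 5.1.** *Fix $k$ and $D\ge1$. Given a plane instance and a feasible set $A$, one can find in time $N^{O(D+k)}$ a feasible set that costs no more than any feasible set $D$-close to $A$.*

*Proof.* We run the following for every face $z$ of $A$ and return the best result.

Measure distances from $z$ in $\Gamma(A)$. An edge of $A$ is *near* if its distance is at most $D$. A vertex is *remote* if its distance exceeds $D+2k$, and an edge of $A$ is *remote* if both its ends are. An edge is at least as far from $z$ as each of its ends, so every remote element has distance greater than $D+2k$.

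Obtain $B$ from $A$ by replacing the remote edges with a maximal forest of remote edges. Then $B$ is connected and spanning. Let $u'$ give capacity $k$ to all remote elements and agree with $u$ elsewhere.

Call $F$ *admissible* if it contains all edges of $A$ that are not near. For such $F$, put $F'=F\setminus(A\setminus B)$.

*Claim 1. An admissible set $F$ is feasible for $u$ if, and only if, $F'$ is feasible for $u'$.*

A deficient separator of $F'$ contains no remote element. The ends of every edge in $A\setminus B$ are joined in $F'$ by a path of remote elements. So such a separator is also a deficient separator of $F$.

Conversely, let $Y$ be a deficient $(s,t)$-separator of $F$. Let $M\subseteq Y\cup(A\setminus F)$ be a minimal $(s,t)$-separator of $A\cup F$. As $A$ is feasible, $M$ contains an edge of $A\setminus F$, and this edge is near.

Suppose that $M$ also contains a remote element. Link the two by a sequence as in Lemma 2.2(2), and delete from it the edges of $F\setminus A$. Each deleted edge lies inside a face of $A$, so consecutive remaining members lie on a common face of $A$. Their distances from $z$ are odd and change by at most 2 at each step. They therefore take all $k$ odd values in the interval $(D,D+2k]$. The members with these distances are vertices or edges that are not near. So they belong to $Y$, which is impossible.

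Thus $M\cap Y$ contains no remote element. It is a separator of $F'$ and is deficient for $u'$. This proves Claim 1.

*Claim 2. Let $F$ be $D$-close to $A$, witnessed by a face $z_0\subseteq z$ of $A\cup F$. Then $F$ is admissible. Moreover, every face of $K=B\cup F'$ has distance at most $\rho=2D+2k+2$ in $\Gamma(K)$ from the face containing $z_0$.*

Admissibility follows from Lemma 2.2(1). Call the edges of $F\setminus A$ *new*.

We first show that every non-remote vertex $v$ has distance at most $\rho-1$ from $z_0$ in $\Gamma(A\cup F)$. Take a shortest path from $z$ to $v$ in $\Gamma(A)$. If none of its faces contains a new edge, it is also a path in $\Gamma(A\cup F)$. Otherwise, consider its last face that contains a new edge. Every face of $A\cup F$ inside that face has a new edge on its boundary. So the next element on the path has distance at most $D+2$ from $z_0$. The rest of the path lies in $\Gamma(A\cup F)$ and has length at most $D+2k-1$.

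Now a face of $K$ either has a new edge on its boundary or is a face of $B$. In the second case it has a non-remote vertex on its boundary. Otherwise its boundary would be a forest, so it would be the only face of $B$ and would be incident with the vertices on $z$, which are not remote. In both cases Lemma 2.2(1) gives Claim 2.

To apply Theorem 3.3, delete $A\setminus B$ from $G$. Replace every vertex $v$ of degree $d$ by a path with $d$ vertices. Attach the edges at $v$ to this path in their cyclic order, one to each vertex and all on the same side. The resulting plane graph has maximum degree 3. Give the edges of these paths cost zero and a special label, and add them to $B$.

Let $\hat K$ be the expansion of a graph $K$ as in Claim 2. It has the same faces as $K$. Every face at a vertex $v$ is equal or adjacent to the face on the other side of the path of $v$. So two faces at distance 2 in $\Gamma(K)$ have distance at most 2 in the dual of $\hat K$. By Claim 2 and Lemma 3.2, the graph $\hat K$ has congestion at most $2\rho+1$.

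Record by labels the capacities $u'$, the requirements, and which edges of $B$ are near. The original vertices are the components of the specially labeled edges. An MS O formula depending only on $k$ then says that a set contains all edges of $B$ that are not near and is feasible for $u'$. Indeed, it suffices to quantify over $s$, $t$, and fewer than $k$ further elements, and to express the existence of a path.

Apply Theorem 3.3 with $w=2\rho+1$. If it returns a set, contract the paths and add back $A\setminus B$. The result is feasible by Claim 1. By Claims 1 and 2, it costs no more than any feasible set that is $D$-close to $A$ by way of a face inside $z$. ∎

**Theorem 5.2.** *For every fixed $k$, the restriction of Survivable Spanning Subgraph of order $k$ to planar graphs has a PTAS. Its running time is $g(k,\varepsilon)\cdot N^{O(k/\varepsilon)}$ for a computable function $g$.*

*Proof.* Embed $G$ in the plane. Let $\eta=\varepsilon/4$, and choose $D$ as in Theorem 4.2. Start with $A=E$. As long as Lemma 5.1 yields a feasible set of cost less than $(1-\eta/|E|)\,c(A)$, replace $A$ by this set. Since costs are integers, this happens $O(|E|\eta^{-1}\log(2+c(E)))$ times.

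Let $O$ be optimal. On termination, each set $F_i$ of Theorem 4.2 satisfies $c(A)-c(F_i)\le\eta c(A)/|E|$. Hence
$$(1-\eta)c(A)-c(O)\le\eta c(A),$$
and so $c(A)\le c(O)/(1-2\eta)\le(1+\varepsilon)c(O)$. ∎

Theorem A is a special case.

**Laminar cut cover.** Thin moves are found by a dynamic program of the kind used in [20].

**Lemma 5.3.** *Fix $w$ and a rational $0<\gamma<1$. Given a solution $A$ with its duties and free edges, and a set $A^*\subseteq A$, one can find in time $N^{O(w)}$ a $w$-thin move $(A',P)$ with $A'\subseteq A^*$ that minimizes $c(P)-(1-\gamma)c(A')$.*

*Proof.* An *item* is a piece or a link of $A^*$. A piece has its cost as weight, and a link $f$ has weight $-(1-\gamma)c(f)$. There are polynomially many items.

For a node $x$ and a set $I$ of at most $w$ items through $x$, we compute the least total weight of the chosen items whose highest node is $x$ or lies below $x$. The choice is subject to three conditions: the chosen items through $x$ are exactly those in $I$, thinness holds below $x$, and the covering condition of Definition 4.5 holds below $x$.

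This value is the weight of the items in $I$ with highest node $x$, plus one term for each child $x'$ of $x$. The term is the least value at $x'$ over the sets that agree with $I$ on the items containing the edge $xx'$.

The covering condition for the edge $xx'$ depends only on these items, because the duties of a link lie on its path. If the condition fails, the term is infinite. The least value at the root is the required minimum. ∎

**Theorem 5.4.** *Let $\mathcal C$ be a class of graphs with an excluded minor. The restriction of Laminar Cut Cover to graphs in $\mathcal C$ has a PTAS.*

*Proof.* Choose $h$ such that all graphs in $\mathcal C$ are $K_h$-free. We may assume that $\varepsilon$ is rational. Let $\gamma=\varepsilon/12$ and $\delta=\gamma^2/4$, and choose $w$ by Theorem 4.6. Start with the set $A$ of all links, and work in phases until $c(A)=0$ or the algorithm stops.

At the start of a phase, compute duties and free edges for $A$, and set $A^*=A$. As long as Lemma 5.3 finds a move $(A',P)$ with $c(P)<(1-\gamma)c(A')$, record it and remove $A'$ from $A^*$. Each such step removes at least one link. When no such move remains, there are two cases.

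Suppose first that $c(A\setminus A^*)\ge\gamma c(A)$. Take $A^*$, a cheapest link for every recorded piece, and the links of Lemma 4.4. This is a solution, because every tree edge is free, or lies in a duty of a link in $A^*$, or lies on a recorded piece. Its cost is at most
$$c(A)-\gamma^2c(A)+2\delta c(A)=(1-\gamma^2/2)\,c(A).$$
We start the next phase with this solution. The number of phases is therefore polynomial.

Suppose now that $c(A\setminus A^*)<\gamma c(A)$. We stop and return $A$. Let $O$ be optimal, and let $(A_i,P_i)$ be the moves of Theorem 4.6. Each pair $(A_i\cap A^*,P_i)$ is again a $w$-thin move, so $c(P_i)\ge(1-\gamma)c(A_i\cap A^*)$. Summing over $i$ gives
$$c(O)+2\gamma c(A)\ge(1-\gamma)(1-3\gamma)\,c(A)\ge(1-4\gamma)\,c(A).$$
Thus $c(A)\le c(O)/(1-6\gamma)\le(1+\varepsilon)c(O)$. ∎

## 6 Other applications

**Connectivity augmentation.** Suppose that a spanning subgraph $G_0$ of $G$ is given, and we want to raise its connectivity by buying further edges of $G$. If $G_0$ is a tree and the goal is 2-edge-connectivity, this is Weighted Tree Augmentation. Giving the edges of $G_0$ cost zero in Theorem 5.2 yields the following.

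**Corollary 6.1.** *For every fixed $k$, minimum-cost augmentation of an arbitrary $G_0$ to edge- or vertex-connectivity $k$ has a PTAS when $G$ is planar.*

With an excluded minor we can raise an odd edge-connectivity by one, and this connectivity need not be bounded.

**Corollary 6.2.** *Let $\mathcal C$ be a class of graphs with an excluded minor. There is a PTAS for the following problem: given $G\in\mathcal C$, an odd number $\lambda$, and a $\lambda$-edge-connected spanning subgraph $G_0$, find a minimum-cost set of further edges that makes $G_0$ $(\lambda+1)$-edge-connected.*

*Proof.* For odd $\lambda$, no two cuts of $G_0$ of size $\lambda$ cross [10]. Their sides that avoid a fixed vertex therefore form a laminar family, which can be computed in polynomial time. Each side of a minimum cut is connected. Apply Theorem 5.4, with the edges outside $G_0$ as links. ∎

The case $\lambda=1$ contains Theorem B.

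**Minor closed classes.** Tree augmentation is APX-hard on general graphs [15]. Theorem B therefore gives a complete classification.

**Corollary 6.3.** *Assume $\mathrm P\ne\mathrm{NP}$, and let $\mathcal C$ be a minor closed class. Weighted Tree Augmentation, restricted to instances in which the tree and the links together form a graph in $\mathcal C$, has a PTAS if, and only if, $\mathcal C$ is not the class of all graphs.*

## 7 Further research

The main question left open is whether Theorem 5.2 holds on every class with an excluded minor. Planarity enters through Lemma 2.2(2), which keeps the members of a minimal separator next to each other. The proof of Theorem 4.6 does without this, but it needs a family of cuts that do not cross.

In both algorithms the degree of the polynomial grows as $\varepsilon$ decreases. We do not know whether this is necessary. It would also be interesting to allow vertices with requirement zero in Theorem 5.2. The current solution is then no longer spanning, so its small cuts no longer describe the states of the dynamic program.
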